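\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Magnetization of Hubbard models at positive temperature]{Spontaneous magnetization of Hubbard models and frustrated quantum ferromagnets at positive temperature}
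\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional Hubbard model, with finite on-site repulsion and finite-range hopping, can be spontaneously magnetized at positive temperature. The theorem applies, in a window of temperatures, to periodic models made of weakly coupled cells with a large ground state spin and ferromagnetic superexchange. One example is a half-filled nearest-neighbor model on a decorated Lieb lattice. We also prove order for large quantum spins with frustrated and multi-spin interactions. Both results follow from a stability theorem: low-temperature order of classical $O(3)$ spins survives all small, quasi-local, symmetric perturbations, of either sign. Its proof is a self-contained renormalization group argument which uses no reflection positivity, correlation inequalities or loop representation.
\end{abstract}

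\maketitle

\section{Introduction}

Spin-wave theory predicts that a continuous symmetry is broken in three dimensions whenever long-wavelength deformations of the ordered state have a large enough stiffness. The prediction is insensitive to the details of the interaction, but nearly all proofs depend on them. Reflection positivity \cite{FSS,DLS} is an algebraic property which a generic perturbation destroys, and it does not apply to quantum ferromagnets at all.

For the quantum Heisenberg ferromagnet, Correggi, Giuliani and Seiringer \cite{CGS} proved that spin-wave theory gives the leading term of the free energy. Large spin had been treated in \cite{CG}, and the planar case was completed in \cite{Kl}. Spontaneous magnetization and Bloch's law were recently established in \cite{OA1,OA2}. Those proofs rest on a positive random loop representation, stable polynomials and a determinant identity. They are therefore tied to two-body exchange with non-negative couplings, and they do not allow an antiferromagnetic next-neighbor term, however small.

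This restriction matters for the question behind the Heisenberg model, namely whether electrons with a spin-independent repulsion form a magnet. The standard setting is the Hubbard model \cite{L93,Ta}, whose effective spin interactions contain many-body terms of both signs. Magnetized ground states were found by Nagaoka \cite{Na}, Lieb \cite{L89}, Mielke \cite{Mi} and Tasaki \cite{T92,T03}, and for several orbitals by Li, Lieb and Wu \cite{LLW}. At positive temperature, order is excluded in one and two dimensions \cite{KT}. We know of no Hubbard model with finite repulsion for which a spontaneous magnetization has been proved at positive temperature.

Here we prove it for a class of such models. We also treat quantum spin systems with general finite-range interactions, at large spin. In both cases we measure the direction of every spin, and show that the law of the outcome is a classical Gibbs measure with a small perturbation of uncontrolled sign. The main work is to show that no perturbation of this kind can destroy the order.

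The closest earlier result is Balaban's proof of symmetry breaking for a classical $N$-vector model, by a renormalization group analysis developed over a series of papers; see \cite{B1,B2,BO}. We know of no statement there that covers the measures arising here, and our argument is independent of that series. It does use the general scheme of block spins, polymer activities, large-field regulators and extraction of the quadratic part, which we take from Balaban, Gaw\c edzki and Kupiainen \cite{GK}, and Brydges and Yau \cite{BY}. Rapidly growing scales are familiar from the work of Fr\"ohlich and Spencer \cite{FS}. Coherent states were used to pass from classical to quantum spins by Lieb \cite{L73} and, for phase transitions in reflection positive models, by Biskup, Chayes and Starr \cite{BCS}. Local conjugations of the kind used in Section~\ref{sec:quant} are developed in \cite{DFF}.

Section~\ref{sec:model} states the results. Section~\ref{sec:class} introduces the classical representation and the stability theorem, from which the results are deduced in Section~\ref{sec:quant}. The stability theorem is proved in Sections~\ref{sec:iter} and~\ref{sec:step}, and two auxiliary lemmas in the appendix.

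We write $C$ for constants whose value may change from line to line.

\section{Models and Main Results}\label{sec:model}

Let $\T=\T_N=(\Z/N\Z)^3$, with the sup distance. We write $X^s$ for the set of points within distance $s$ of $X$, and $x^s=\{x\}^s$. For a family $(a_x)$ we put $a(X)=\sum_{x\in X}a_x$. For a translation invariant Hamiltonian $H$ with spin operators $\vec S_x$, the free energy in a field $b$ and the spontaneous magnetization are
\begin{equation}
f(\beta,b)=-\lim_{N\to\infty}\frac1{\beta N^3}\ln\Tr e^{-\beta(H-b\sum_xS^3_x)},\qquad m(\beta)=-\partial_b^+f(\beta,0).
\end{equation}
The zero-field Gibbs state on the torus is denoted by $\langle\cdot\rangle$.

\subsection*{Hubbard models} Attach to each $x\in\T$ a copy of a finite set of sites, the \emph{cell}. Let $\vec S_x$ be the total spin of its electrons, and
\begin{align}
H&=\sum_xH_x+\epsilon\sum_x\sum_{i=1}^3V_{x,i},\label{hub}\\
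H_x&=\sum_{a,b,\sigma}t_{ab}\,c^\dagger_{xa\sigma}c_{xb\sigma}+\sum_aU_a\,n_{xa\uparrow}n_{xa\downarrow}+\text{const},\nonumber\\
V_{x,i}&=\sum_{a,b,\sigma}t^i_{ab}\big(c^\dagger_{xa\sigma}c_{x+e_i,b\sigma}+\text{h.c.}\big).\nonumber
\end{align}
All coefficients are real, $t_{ab}=t_{ba}$, and the diagonal entries $t_{aa}$ include the chemical potential. Traces are over the full Fock space. We normalize the lowest eigenvalue of $H_x$ to zero, and assume that its kernel is a single multiplet of spin $S$, with projection $P_x$.

For $x'=x+e_i$, second order perturbation theory gives the superexchange
\begin{equation}\label{super}
-P_xP_{x'}V_{x,i}(H_x+H_{x'})^{-1}V_{x,i}P_xP_{x'}=\big(\kappa_i-J_i\,\vec S_x\cdot\vec S_{x'}\big)P_xP_{x'}
\end{equation}
with real numbers $\kappa_i,J_i$; see Section~\ref{sec:quant}.

\begin{theorem}\label{thm:hub}
There are universal constants $g_0,c_0,C>0$ with the following property. Suppose that $0<J\le J_i\le2J$ for $i=1,2,3$. Then for all sufficiently small $\epsilon>0$, and all $\beta$ such that $g:=\beta\epsilon^2JS^2$ lies in $[g_0,c_0S^{1/6}]$,
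\begin{equation}
m(\beta)\ge S(1-Cg^{-1/2}).
\end{equation}
Moreover, $\langle\vec S_x\cdot\vec S_y\rangle\ge S^2(1-Cg^{-1/2})$ for all $x\ne y$, on a sequence of tori with $N\to\infty$.
\end{theorem}

The interval is non-empty as soon as $S$ exceeds a universal constant. The graph need not be bipartite, and no particle-hole symmetry is assumed.

For an explicit example, let the cell be a star with center $0$ and leaves $1,\dots,2S+1$, and join leaf $i\le3$ to the center of the cell at $x+e_i$. This is the three-dimensional Lieb lattice with pendant sites added. The Hamiltonian is
\begin{equation}\label{star}
\begin{split}
H={}&-\sum_{x,\sigma}\Big(t\sum_{j=1}^{2S+1}c^\dagger_{xj\sigma}c_{x0\sigma}+t'\sum_{i=1}^3c^\dagger_{xi\sigma}c_{x+e_i,0\sigma}+\text{h.c.}\Big)\\
&+U\sum_{x,a}(n_{xa\uparrow}-\tfrac12)(n_{xa\downarrow}-\tfrac12).
\end{split}
\end{equation}
It is half filled, and by Lieb's theorem \cite{L89} its ground state has spin $S$ per cell.

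\begin{theorem}\label{thm:star}
There are universal constants $S_0,g_1,c_1>0$, with $g_1<c_1S_0^{1/6}$, such that the following holds. Fix $S\ge S_0$ and $t>0$, take $U$ sufficiently large, and then $t'>0$ sufficiently small. The model \eqref{star} has $m(\beta)\ge S/2$ whenever $g_1\le\beta t'^2/U\le c_1S^{1/6}$.
\end{theorem}

\subsection*{Spin systems} Let $h$ be a function of unit vectors $\phi_x\in\Sph$, $|x|\le R$, and let $h_x$ be its translates. We call $h$ \emph{ferromagnetic} if it is $C^4$, is invariant under $O(3)$, vanishes on constant configurations, and satisfies, for some $c>0$,
\begin{equation}\label{ferro}
h(\phi)\ge c\sum_{i=1}^3|\phi_{e_i}-\phi_0|^2 .
\end{equation}
If $h$ is a real polynomial in the scalar products $\phi_x\cdot\phi_y$, let $\hat h_x$ be the operator obtained by substituting $\vec S_x/S$ for $\phi_x$ and symmetrizing each monomial.

\begin{theorem}\label{thm:spin}
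For every ferromagnetic polynomial $h$ there are $\beta_0,c_2,C>0$ such that the spin $S$ Hamiltonian $H=\sum_x\hat h_x$ satisfies $m(\beta)\ge S(1-C\beta^{-1/2})$ whenever $\beta_0\le\beta\le c_2S^{1/4}$.
\end{theorem}

Take, for instance, a ferromagnetic coupling $J_1$ on the edges of $\Z^3$ and an antiferromagnetic coupling $J_2$ on the face diagonals. In any quadrilateral the sum of the squared diagonals is at most the sum of the squared sides. Hence the energy can be written in the form \eqref{ferro} for all $0\le J_2<J_1/4$, which is the whole range in which the classical ferromagnet has a positive stiffness. Small biquadratic and ring exchange terms of either sign can be added.

These results have limits. The spin must be very large, the Hubbard models have a charge gap, and the window of temperatures does not extend down to zero. Order is expected to persist below the window, but we do not prove this.

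We end with an outline of the renormalization group argument. At stiffness $g$ we average over blocks whose side $L$ is a small power of $g$, and the stiffness becomes $gL$. This gain is so large that each step may lose a small power of $g$ in most estimates. Three observations then keep the proof short.
\begin{enumerate}
\item The fluctuation field is tangent to a varying background. After we add an independent radial Gaussian field, it becomes a flat $\R^3$-valued field whose covariance does not depend on the background.
\item The perturbation only needs to be measurable. Gaussian integration supplies the smoothness needed to extract its quadratic part, and the remainder contracts by almost $L^{-2}$.
\item A region of large fields is separated from its surroundings by a slowly varying cutoff, whose cost is a small fraction of the energy that remains available.
\end{enumerate}

\section{Classical Representation}\label{sec:class}

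For $\phi\in\Sph$, let $|\phi\rangle$ be the unit vector in the spin $S$ multiplet with $\phi\cdot\vec S\,|\phi\rangle=S|\phi\rangle$, and put
\[
\Pi(\phi)=(2S+1)|\phi\rangle\langle\phi|+(1-P).
\]
For spin systems $P=1$. With $d\phi$ the normalized surface measure, $\int\Pi\,d\phi=1$ and $\int\phi\,\Pi\,d\phi=P\vec S/(S+1)$; see \cite{L73}. Hence $W(\phi)=\langle\prod_x\Pi_x(\phi_x)\rangle$ is a probability density, and for $x\ne y$
\begin{equation}\label{husimi}
\langle P_x\vec S_x\cdot P_y\vec S_y\rangle=(S+1)^2\int\phi_x\cdot\phi_y\,W(\phi)\,d\phi .
\end{equation}

An \emph{activity of range $R$} is a family of real measurable functions $K(X,\phi)$, $X\subset\T$, such that
\begin{itemize}
\item $K(\emptyset,\phi)=1$, and $K(X,\phi)$ depends only on the spins in $X^R$;
\item $K(X\cup X',\phi)=K(X,\phi)K(X',\phi)$ if $\dist(X,X')>2R$;
\item $K$ is invariant under $O(3)$ and covariant under translations.
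\end{itemize}
The following theorem is the basis of all our results.

\begin{theorem}\label{thm:stab}
Let $h$ be ferromagnetic. There are $g_0$ and $C$, depending only on $R$, $c$ and a bound on the $C^4$ norm of $h$, and for each $g\ge g_0$ a sequence of even integers $N_k\to\infty$, with the following property. Let
\begin{equation}\label{W0}
W(\phi)=\mathrm{const}\cdot e^{-g\sum_xh_x(\phi)}\sum_{X\subset\T}K_0(X,\phi)
\end{equation}
be a probability density on $\T=\T_{N_k}$, where $K_0$ is an activity of range $R$ with $|K_0(X,\phi)|\le g^{-|X|}$. Then, for all $x,y\in\T$,
\[
\int\phi_x\cdot\phi_y\,W(\phi)\,d\phi\ge1-Cg^{-1/2}.
\]
\end{theorem}

With $K_0(X)=\prod_{x\in X}(e^{-v_x}-1)$, this includes the classical models with energy $g\sum h_x+\sum v_x$, for any $O(3)$-invariant measurable $v$ of range $R$ with $|v|\le1/(2g)$.

\section{Proof of Theorems~\ref{thm:hub}--\ref{thm:spin}}\label{sec:quant}

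We shall write $W$ in the form \eqref{W0} as follows. Suppose that $F_X(z)$, $z\in\mathbb C^X$, are entire functions such that setting $z_x=0$ in $F_X$ gives $F_{X\setminus x}$. Put
\begin{equation}\label{mob}
K_0(X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}F_Y(1,\dots,1)=\int_{[0,1]^X}\prod_{x\in X}\frac{\partial}{\partial z_x}F_X(z)\,dz .
\end{equation}
Then $F_\T(1,\dots,1)=\sum_XK_0(X)$. By Cauchy's estimate, $|K_0(X)|\le g^{-|X|}$ follows from
\begin{equation}\label{cauchy}
|F_X(z)|\le C_*^{|X|}\qquad\text{for }|z_x|\le1+C_*g .
\end{equation}
In both applications $F_X$ factorizes over distant parts of $X$, and $F_X(1,\dots,1)$ is real. It is invariant under rotations and, by time reversal, under $\phi\to-\phi$. So $K_0$ is an activity, and only \eqref{cauchy} needs proof.

Fix $\phi$, and let $\nu_x=P_x(S-\phi_x\cdot\vec S_x)\ge0$ and $\nu=\sum_x\nu_x$. Let $A$ be a fixed polynomial in the operators $\vec S_x/S$, $x\in Y$, acting on the multiplets, and let $A(\phi)$ be its classical value. Then for unit vectors $\Psi$ and $0\le s\le1$,
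\begin{equation}\label{semi}
\big|\langle\Psi,e^{s\nu}(A-A(\phi))e^{-s\nu}\Psi\rangle\big|\le CS^{-1/2}\langle\Psi,(1+\nu(Y))\Psi\rangle .
\end{equation}
Indeed, $A-A(\phi)$ is a sum of non-empty products of the bounded operators $\nu_x/S$ and $S^\pm_x/S$, with $S_x^\pm$ taken relative to the axis $\phi_x$. Conjugation multiplies each product by a bounded number. The rightmost factor maps $\Psi$ to a vector of norm at most $CS^{-1/2}\|(1+\nu_x)^{1/2}\Psi\|$.

\subsection{Spin systems} Let $g=\beta$ and
\[
F_X(z)=\langle\phi|e^{-A}|\phi\rangle,\qquad A=\beta\sum_{x\in X}z_x(\hat h_x-h_x(\phi)),
\]
where $|\phi\rangle$ is the product state. The vector $\Psi(s)=e^{(1-s)\nu}e^{-sA}|\phi\rangle$ has norm one at $s=0$, and solves
\[
\Psi'=-\big(\nu+e^{(1-s)\nu}Ae^{-(1-s)\nu}\big)\Psi .
\]
Let $|z_x|\le1+e\beta$, and let $\beta^2S^{-1/2}$ be small enough. Then \eqref{semi} gives $\frac d{ds}\ln\|\Psi\|\le|X|$. This proves \eqref{cauchy} with $C_*=e$. Theorem~\ref{thm:stab} and \eqref{husimi} yield $\langle\vec S_x\cdot\vec S_y\rangle\ge S^2(1-C\beta^{-1/2})$ on the tori $\T_{N_k}$.

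\subsection{Hubbard models} We first check \eqref{super}. The multiplet has a fixed particle number, which $V_{x,i}$ changes by one. Writing the resolvent as $\int_0^\infty e^{-s(H_x+H_{x'})}ds$ expresses the left side through the operators $Pce^{-sH}c^\dagger P$ and $Pc^\dagger e^{-sH}cP$ of the two cells. These are tensor operators of rank at most one. By the Wigner--Eckart theorem they are affine in $\vec S$, and rotation invariance gives \eqref{super}.

Put $E_x=\sum_i(\kappa_i-J_iS^2\phi_x\cdot\phi_{x+e_i})$. Up to a constant, $\beta\epsilon^2E_x=gh_x$, with the ferromagnetic function $h=\sum_i(J_i/J)(1-\phi_0\cdot\phi_{e_i})$. On the Fock space of the cells in $X^1$, let
\begin{gather*}
H(z)=H(X^1)+\epsilon\sum_{x\in X}\sum_iz_xV_{x,i}-\epsilon^2\sum_{x\in X}z_x^2E_x,\\
F_X(z)=Z_0^{-|X^1|}\Tr\Big[e^{-\beta H(z)}\prod_{x\in X^1}\Pi_x(\phi_x)\Big].
\end{gather*}
Here $H(X^1)=\sum_{x\in X^1}H_x$, and $Z_0=\Tr e^{-\beta H_x}\Pi(\phi_x)\ge2S+1$ does not depend on $\phi_x$. All operators are even in the fermions, so $F_X$ factorizes. We take $|z_x|\le1+C_*g$, with $C_*$ a universal constant fixed below. In this subsection $O(\cdot)$ may depend on the cell and the $t^i_{ab}$, but not on $X$, $\phi$ or $\epsilon$. Note that $\beta\epsilon^2$ is bounded above and below.

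For a bond $e=(x,x')$ with $x'=x+e_i$, write $V_e=V_{x,i}$, $z_e=z_x$, $P_e=P_xP_{x'}$, $Q_e=1-P_e$ and $R_e=(H_x+H_{x'})^{-1}Q_e$. Let
\[
T=\sum_ez_eT_e,\qquad T_e=R_eV_eP_e-P_eV_eR_e .
\]
Then $[T_e,H(X^1)]=Q_eV_eQ_e-V_e$. The $n$-fold commutator of $T$ with a local operator has norm at most $O(1)^nn!$. For small $\epsilon$ the commutator series therefore converges, and
\begin{equation}\label{SW}
\begin{split}
e^{\epsilon T}H(z)e^{-\epsilon T}={}&H(X^1)+\epsilon\sum_ez_eQ_eV_eQ_e\\
&+\epsilon^2\sum_{e,e'}z_ez_{e'}Y_{ee'}-\epsilon^2\sum_xz_x^2E_x+O(\epsilon^3|X|).
\end{split}
\end{equation}
Here $Y_{ee'}=\frac12[T_e,V_{e'}+Q_{e'}V_{e'}Q_{e'}]$ vanishes for disjoint bonds, and $P_eY_{ee}P_e$ is the operator \eqref{super}. For distinct adjacent bonds, $Y_{ee'}$ changes the particle number of the two outer cells, so its compression to the multiplets vanishes.

Let $\bar\nu=\sum_{x\in X^1}(1-P_x)$ count the excited cells, let $e^{2M}$ be the dimension of the Fock space of a cell, and put
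\[
G_s=(1-s)\nu+(2s-1)M\bar\nu .
\]
Denote by $A_s$ the operator \eqref{SW} multiplied by $\beta$ and conjugated by $e^{G_s}$. This conjugation preserves supports, commutes with the $P_x$ and $H_x$, and changes the norm of each $T_e$ and $V_e$ by a bounded factor. So the remainder is still $O(\epsilon^3|X|)$.

Let $Y$ be a local term whose compression to the multiplets vanishes, and let $Q$ be the complementary local projection. In any state,
\[
\epsilon^2|\langle Y\rangle|\le2\epsilon^2\|Y\|\langle Q\rangle^{1/2}\le\epsilon\langle Q\rangle+O(\epsilon^3).
\]
This applies to all second order terms in \eqref{SW}, except for the differences between \eqref{super} and its classical value. To those we apply \eqref{semi}. With $\Delta$ the spectral gap of $H_x$, we obtain
\[
\operatorname{Re}A_s\ge\beta(\Delta-O(\epsilon))\bar\nu-Cg^3S^{-1/2}(\nu+|X|)-O(\epsilon|X|).
\]
If $c_0$ and then $\epsilon$ are small, the right side is at least $2M\bar\nu-\nu-|X|=G_s'-|X|$. We differentiate in $s$ as before. Since the conjugates of $e^{\pm\epsilon T}$ have norm $e^{O(\epsilon|X|)}$, we find
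\[
\|e^{G_1}e^{-\beta H(z)}e^{-G_0}\|\le e^{2|X|}.
\]
Consider a product vector in which $j$ cells are excited and the others are in their states $|\phi_x\rangle$. It has $\nu=0$, so the corresponding diagonal element of $e^{-\beta H(z)}$ is at most $e^{2|X|-2Mj}$ in modulus. Summing over such vectors gives $|F_X(z)|\le e^{2|X|}2^{|X^1|}$. This is \eqref{cauchy} with $C_*=2^{27}e^2$.

The energy of a Gibbs state exceeds the ground state energy by at most $\beta^{-1}$ times the entropy. Hence $\langle H_x\rangle=O(\epsilon)$ and $\langle1-P_x\rangle=O(\epsilon)$. Theorem~\ref{thm:stab} and \eqref{husimi} now give the correlation bound of Theorem~\ref{thm:hub}.

\subsection{The magnetization} Suppose that $\langle\vec S_x\cdot\vec S_y\rangle\ge m_0^2$ for $x\ne y$, along a sequence of tori. The total spin $j$ is at most a constant times $N^3$, and $\langle j(j+1)\rangle\ge m_0^2N^3(N^3-1)$. So for $m_1<m_0$ the probability of $j\ge m_1N^3$ stays bounded away from zero. Keeping only the top state of each such multiplet in the trace gives $f(\beta,b)\le f(\beta,0)-bm_1$ for $b>0$. Thus $m(\beta)\ge m_0$, which completes the proof of Theorems~\ref{thm:hub} and~\ref{thm:spin}.

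\subsection{The example} For large $U$, the low-lying states of a star are singly occupied. They are governed to leading order by $(4t^2/U)\,\vec s_0\cdot\sum_{j\ge1}\vec s_j$, where $\vec s_a$ is the spin at site $a$. This operator has a unique lowest multiplet, in which the leaves have spin $S+\frac12$ and the total spin is $S$. On it,
\[
P\vec s_0P=-\frac{P\vec S}{2(S+1)},\qquad P\vec s_jP=\frac{(2S+3)P\vec S}{2(S+1)(2S+1)} .
\]
Take $\epsilon=t'$. As $U\to\infty$, the operator \eqref{super} multiplied by $U$ converges to the compression of $4\vec s_{x,i}\cdot\vec s_{x',0}-1$. The three $J_i$ are equal by symmetry, and
\[
UJ_i\to\frac{2S+3}{(2S+1)(S+1)^2}.
\]
So $\frac12\le UJ_iS^2\le2$ for large $S$ and $U$, and Theorem~\ref{thm:star} follows from Theorem~\ref{thm:hub}.

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:iter}

To each large $g$ we associate $\eta=g^{-1/10}$ and six further parameters $\tau,L,\ell,\lambda^{-1},\rho,\Lambda$. Each of these is a fixed positive power of $g$, with $L$ rounded down to an even integer. We put $g'=gL$, and a prime denotes the value of a parameter at $g'$. The exponents are chosen in the order listed, each so small that
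\begin{equation}\label{scales}
\begin{gathered}
\tau^{C_1}\le\eta^{-1},\qquad L^{C_1}\le\tau,\qquad \ell^{C_1}\le L,\qquad\lambda^{-C_1}\le\ell,\\
\rho^{C_1}\le\lambda/\lambda'\le\lambda^{-1},\qquad\Lambda^{C_1}\le\rho .
\end{gathered}
\end{equation}
This is possible because $\lambda/\lambda'$ is itself a positive power of $g$. All exponents $C$ below are universal, and the constant $C_1$ is taken large compared with them. We write $\Theta$ for a quantity of the form $\tau^C$, and always assume that $g$ is large. Note that $\eta'=\eta L^{-1/10}$, $\tau'\le\tau L^{1/10}$ and $\Lambda'/\Lambda\to\infty$.

Quadratic forms in real fields are extended to $\R^3$-valued fields by summing over components, and $\nabla$ is the lattice gradient.

\begin{definition}\label{def:class}
A probability density on a torus of side at least $L$ is \emph{of class $g$} if
\[
W(\phi)=\mathrm{const}\cdot e^{-\sum_xq_x(\phi)}\sum_{X\subset\T}K(X,\phi),
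\]
with $q$ and $K$ as follows.

The $q_x$ are translates of a non-negative quadratic form. The form $q_x(v)$ depends only on differences of values of $v$ in $x^\rho$, and for nearest neighbors $x,x'$,
\begin{equation}\label{q}
g|v_x-v_{x'}|^2\le\Lambda(q_x(v)+q_{x'}(v)),\qquad\sum_xq_x(v)\le\Lambda g\|\nabla v\|_2^2 .
\end{equation}

The activity $K$ has range $\ell$. With
\[
G(X,\phi)=\exp\sum_{x\in X^\ell}\big((1-\lambda)q_x(\phi)-\tau\big)_+,
\]
it satisfies
\begin{align}
|K(\{x\},\phi)|&\le\eta^{3/2}(1+q(x^\ell;\phi))^2\,G(\{x\},\phi),\label{K1}\\
|K(X,\phi)|&\le\eta^{|X|}G(X,\phi)\qquad\text{for connected $X$ with }|X|\ge2.\label{K2}
\end{align}
Here and below, \emph{connected} means connected by steps of length at most $2\ell$.
\end{definition}

Let $\hat G$ be defined as $G$, with $\lambda/2$ in place of $\lambda$. Separating the sites with $q_x\ge2\tau$, we see that \eqref{K1} implies
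\begin{equation}\label{K3}
|K(\{x\},\phi)|\le\Theta\eta^{3/2}\hat G(\{x\},\phi).
\end{equation}

Divide $\T$ into blocks $B_y=Ly+\{0,\dots,L-1\}^3$, indexed by a coarse torus $\T'$. Let $(Q\phi)_y$ be the average of $\phi$ over $B_y$, and $\hat\phi_y=(Q\phi)_y/|(Q\phi)_y|$, which is defined almost everywhere. Given $\phi$, draw independent block spins $\psi_y\in\Sph$ with density proportional to $e^{-g'|\psi_y-\hat\phi_y|^2}$. The normalization does not depend on $\phi$, so $\psi$ has the density
\begin{equation}\label{RG}
W'(\psi)=\mathrm{const}\int e^{-g'\sum_y|\psi_y-\hat\phi_y|^2}W(\phi)\,d\phi .
\end{equation}

\begin{proposition}\label{prop:step}
Let $g$ be larger than a universal constant, and let $W$ be of class $g$ on a torus whose side is a multiple of $L$ and at least $LL'$. Then $W'$ is of class $g'$.
\end{proposition}

The proof is given in Section~\ref{sec:step}. We now deduce Theorem~\ref{thm:stab}.

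\subsection{The initial density} We can move a small part of the right side of \eqref{ferro} to the other edges of the cube $0^R$, without changing $\sum h_x$. We may thus assume that $h$ is comparable to $|\zeta|^2:=\sum_{|x|\le R}|\phi_x-\phi_0|^2$.

Rotate $\phi_0$ to $e_3$. The stabilizer $O(2)$ forces the Taylor expansion of $h$ to be even, and its quadratic part to be one scalar form applied to both tangent components. Let $q_0$ be $g$ times this form in the differences $v_x-v_0$. Then \eqref{q} holds, $gh\ge c'q_0$ for some $c'>0$, and $|gh-q_0|\le Cg|\zeta|^4\le Cq_0^2/g$. Distinguishing whether or not $q_x\le g^{1/4}$, we find
\[
|e^{q_x-gh_x}-1|\le Cg^{-1/2}\exp\big((1-\lambda)q_x-\tau\big)_+ .
\]
Hence \eqref{W0} is of class $g$, with
\[
K(X)=\sum_{X_0\cup X_1=X}K_0(X_0)\prod_{x\in X_1}(e^{q_x-gh_x}-1).
\]

\subsection{An energy bound} Let $W$ be of class $g$. By \eqref{K2} and \eqref{K3},
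\[
\Big|\sum_XK(X,\phi)\Big|\le2^{|\T|}e^{(1-\lambda/2)q(\T)}.
\]
For a lower bound, suppose that $|\phi_x-e_3|\le1/g$ for all $x$. Then $q_x\le1$ and $|K(X)|\le\eta^{|X|}$. Put $Z(A)=\sum_{X\subset A}K(X)$. For $x\notin A$,
\[
Z(A\cup x)-Z(A)=\sum_{\substack{x\in X\subset A\cup x\\X\text{ connected}}}K(X)\,Z(A\setminus X^{2\ell}).
\]
There are at most $(C\ell^3)^n$ connected sets of size $n$ containing $x$. By induction on $|A|$, it follows that $|Z(A\cup x)/Z(A)-1|\le\eta^{1/2}$. Thus $Z(\T)\ge2^{-|\T|}$, and the normalizing constant in $W$ is at most $g^{C|\T|}$.

Consequently $\int e^{\lambda q(\T)/4}W\le g^{C|\T|}$. By Jensen's inequality and translation invariance, $\E q_x\le C\lambda^{-1}\ln g$. From \eqref{q} and \eqref{scales},
\begin{equation}\label{close}
\E|\phi_x-\phi_{x'}|^2\le g^{-1/2}\qquad\text{for }|x-x'|\le L .
\end{equation}
The vector $\hat\phi_y$ is the point of $\Sph$ closest to $(Q\phi)_y$, and $\E|\psi_y-\hat\phi_y|^2\le C/g'$. Therefore
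\begin{equation}\label{close2}
\E|\psi_y-\phi_x|^2\le Cg^{-1/2}\qquad\text{for }x\in B_y .
\end{equation}

\subsection{Iteration} Let $g^{(0)}=g$, $L_j=L(g^{(j)})$ and $g^{(j+1)}=g^{(j)}L_j$, and put $N_k=L_0\cdots L_k$. By Proposition~\ref{prop:step} we can take block spins $k$ times, ending on a torus of side $L_k$. Follow two given spins through the successive blocks that contain them. Use \eqref{close2} at each step, and \eqref{close} on the last torus. The triangle inequality in $L^2$ gives
\[
\big(\E|\phi_x-\phi_y|^2\big)^{1/2}\le C\sum_{j\ge0}(g^{(j)})^{-1/4}\le Cg^{-1/4}.
\]
This proves Theorem~\ref{thm:stab}.

\section{Proof of Proposition~\ref{prop:step}}\label{sec:step}

The proof has six steps. In Steps 1 and 2 we construct the new quadratic form. In Step 3 we write $W'$ as a Gaussian expectation, and in Step 4 we expand it to define the new activity. Step 5 treats large fields, and Step 6 proves \eqref{K1} and \eqref{K2} at the new scale.

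Throughout, $x$ is a site of $\T$, while $y,z$ are sites of $\T'$, and $B(Y)=\bigcup_{y\in Y}B_y$. We put
\[
r=\lfloor\rho/10\rfloor,\qquad D=\lfloor\ell/10\rfloor,\qquad\mu=L^{-4}.
\]

\subsection{Step 1} For fields $v$ on $\T$ and $w$ on $\T'$, let
\[
F_y(v,w)=q(B_y;v)+g'|w_y-(Qv)_y|^2,\qquad n_y(v)=F_y(v,0),
\]
and define $\cN$ by $\sum_yn_y(v)=\langle v,\cN v\rangle$. The Poincar\'e inequality on a block and \eqref{q} give
\begin{equation}\label{poin}
gL^{-2}\sum_{x\in B_y}|v_x-w_y|^2\le C\Lambda F_y(v,w).
\end{equation}
Applying the upper bound in \eqref{q} to a truncation of $v$, or of $v-v_x$, we also have
\begin{equation}\label{upper}
n_y(v)\le C\Lambda g\sum_{x\in B(y^1)}|v_x|^2,\qquad q_x(v)\le\rho^Cg\sum_{x'\in x^\rho}|\nabla v(x')|^2 .
\end{equation}
The next lemma provides local approximations to the minimizer of $\sum_yF_y(\cdot,w)$ and to $(2\cN)^{-1/2}$. It is proved in the appendix. Put $d_y(w)=g'\sum_{z\in y^{2r}}|w_z-w_y|^2$.

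\begin{lemma}\label{lem:lin}
There are a linear map $\cA$ from fields on $\T'$ to fields on $\T$, and a symmetric invertible operator $\Gamma$ on fields on $\T$, as follows. Both commute with block translations and have a range of at most $r$ blocks. The entries of $\cA$ are at most $\Theta$, and $\cA1=1$. The operators
\[
E_1=\cN\cA-g'Q^T,\qquad E_2=\Gamma\cN\Gamma-\tfrac12
\]
have norm at most $g^{-100}$, and $E_11=0$. With $p_y(w)=F_y(\cA w,w)$, the following hold for all $v$ and $w$.
\begin{enumerate}
\item[(i)] For neighbors $y,z$, $\ g'|w_y-w_z|^2\le C\Lambda(F_y+F_z)(v,w)$. Moreover, $\sum_yp_y(w)\le C\Lambda g'\|\nabla w\|_2^2$.
\item[(ii)] $p(y^2;w)\le\rho^Cd_y(w)$ and $d_y(w)\le\rho^CF(y^{2r};v,w)$.
\item[(iii)] The sum of $g|\nabla\cA w(x)|^2$ over $x\in B(y^1)$ is at most $\rho^Cd_y(w)$, and each term is at most $\rho^CL^{-2}d_y(w)$.
\item[(iv)] If $\chi(Ly)=0$ and $|\nabla\chi|\le\kappa/L$ on $B(y^3)$, then $n_y(\chi v)\le C\Lambda^2\kappa^2n(y^2;v)$.
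\end{enumerate}
\end{lemma}

From now on $(\omega_x)_{x\in\T}$ are independent standard Gaussian vectors in $\R^3$, with expectation $\E$, and $\Xi=\Gamma\omega$.

\subsection{Step 2} For $e\in\Sph$ and $\sigma\perp e$ with $|\sigma|\le2$, let
\[
\mathcal L_e(\sigma)=(1-\tfrac12|\sigma|^2)e+(1-\tfrac14|\sigma|^2)^{1/2}\sigma .
\]
This chart of the sphere preserves area, and $|\mathcal L_e(\sigma)-e|=|\sigma|$.

Fix $x$. For a family $\zeta=(\zeta_{x'})$ of vectors in $\R^2=e_3^\perp$, indexed by $x^{2\ell}\setminus x$, let $\phi^\zeta_x=e_3$ and $\phi^\zeta_{x'}=\mathcal L_{e_3}(\zeta_{x'}/\sqrt g)$. Put $k(\zeta)=K(\{x\},\phi^\zeta)$ if $\phi^\zeta$ is defined and $q_{x'}(\phi^\zeta)\le\tau$ for all $x'\in x^\ell$. Otherwise put $k(\zeta)=0$. By \eqref{K1},
\[
|k(\zeta)|\le\min\{1,\eta^{3/2}\ell^C(1+|\zeta|)^4\}.
\]
Write $\partial_xv=(\sqrt g\,(v_{x'}-v_x))_{x'\in x^{2\ell}\setminus x}$, let ${}^\perp$ denote the first two components, and define
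\[
\Phi_x(\zeta)=\E\,k(\zeta+\partial_x\Xi^\perp).
\]

We have $\frac14\cN^{-1}\le\Gamma^2\le\cN^{-1}$ and $\cN\le C\Lambda g$. Also, $g|v_x-v_{x'}|^2\le C\Lambda\ell\langle v,\cN v\rangle$ for $x'\in x^{2\ell}$. Hence the covariance of $\partial_x\Xi^\perp$ lies between $\ell^{-C}$ and $\ell^C$. Differentiating the Gaussian density shows that $\Phi_x$ and its first four derivatives are bounded by $\eta^{3/2}\ell^C(1+|\zeta|)^4$.

Since $\Phi_x$ is invariant under $O(2)$, it is even, and its Hessian at $0$ is one scalar form applied to both components. Thus, for all $\zeta$,
\begin{equation}\label{taylor}
|\Phi_x(\zeta)-\Phi_x(0)-\mathcal H_x(\zeta)|\le\eta^{3/2}\ell^C|\zeta|^4,
\end{equation}
where $\mathcal H_x$ is a scalar quadratic form, summed over components, of norm at most $\eta^{3/2}\ell^C$. For $|\zeta|\ge1$ this follows from the growth bound alone. Let
\begin{equation}\label{extract}
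c=-\sum_{x\in B_y}\Phi_x(0),\qquad\delta_y(w)=-\sum_{x\in B_y}\mathcal H_x(\partial_x\cA w).
\end{equation}
The number $c$ is independent of $y$, and $|c|\le\Theta\eta^{3/2}$. By Lemma~\ref{lem:lin},
\[
|\delta_y|\le\eta^{3/2}\ell^Cd_y\le\eta\,p(y^{2r}).
\]
The new quadratic form is
\[
q'_y=p_y+\delta_y+\eta\sum_{z\in y^{2r}}(p_z-p_y).
\]
It has range at most $\rho$, and satisfies
\begin{equation}\label{qnew}
q'_y\ge(1-\lambda')p_y,\qquad\sum_yq'_y=\sum_y(p_y+\delta_y)\le2\sum_yp_y .
\end{equation}
By Lemma~\ref{lem:lin}(i), it obeys \eqref{q} with $g'$ and $\Lambda'$.

\subsection{Step 3} Fix $\psi$, and let $\bar\phi=\cA\psi$. For $x\in B_y$, let $\sigma_x$ be the component of $\Xi_x+\bar\phi_x$ orthogonal to $\psi_y$, and put
\[
u_x=\Xi_x\cdot\psi_y,\qquad\phi_x=\mathcal L_{\psi_y}(\sigma_x),\qquad\xi_x=\phi_x-\bar\phi_x .
\]
Define
\[
F^*_y=q(B_y;\phi)+g'|\psi_y-\hat\phi_y|^2+n_y(u).
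\]
If $|\sigma_x|>2$ for some $x\in B_y$, we set $\phi_x=-\psi_y$ and $F_y^*=+\infty$. From now on, $p_y,d_y,\delta_y,q'_y$ without argument are evaluated at $\psi$, and $n_y$ without argument at $\Xi$.

Multiply \eqref{RG} by the constant $\int e^{-\langle u,\cN u\rangle}du$, where $u$ is a real field on $\T$. The change of variables from $(\phi,u)$ to $\omega$ has a constant Jacobian, independent of $\psi$. Let
\[
\gamma_y(v)=2F_y\big((\bar\phi,\psi),(v,0)\big)-2\sum_{x\in B_y}v_x\cdot(E_1\psi)_x,
\]
where $F_y(\cdot,\cdot)$ is the bilinear form of $F_y$. By the definition of $E_1$,
\begin{equation}\label{zero}
\sum_y\gamma_y(v)=0\qquad\text{for every field }v .
\end{equation}
Put
\[
I_y=F^*_y-p_y-n_y-\gamma_y(\xi)-\delta_y-c .
\]
Since $\sum_yn_y=\frac12|\omega|^2+\langle\omega,E_2\omega\rangle$, we obtain the exact formula
\begin{equation}\label{exact}
W'(\psi)=\mathrm{const}\cdot e^{-\sum_yq'_y}\;\E\Big[e^{-\sum_yI_y-\langle\omega,E_2\omega\rangle}\sum_XK(X,\phi)\Big].
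\end{equation}

Call $y$ \emph{wild} if $p_y>L\tau$ or $n_y>\tau^2$, and let $\cW$ be the set of wild sites. Call $y$ \emph{quiet} if $y^\rho\cap\cW=\emptyset$. If $y$ is not wild, \eqref{poin} shows that $|\Xi_x|$, $|\bar\phi_x-\psi_y|$ and $|\sigma_x|$ are at most $\Theta g^{-1/2}$ on $B_y$. In particular $F_y^*$ is then finite.

\begin{lemma}\label{lem:quiet}
If $y$ is quiet and $x\in B_y$, then
\begin{gather*}
I_y=-\delta_y-c+O(\Theta g^{-1/2}),\qquad|I_y|\le\Theta\eta^{3/2},\\
n_y(\xi)\le n_y+\Theta g^{-1/2},\qquad q_x(\phi)\le(1+\lambda/4)q_x(\Xi)+\tau/4 .
\end{gather*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lin}(ii), $d_y\le\rho^CL\tau$. So $|\psi_z-\psi_y|\le\Theta g^{-1/2}$ for $z\in y^{2r}$. Since $\cA1=1$, we have on $B(y^1)$
\[
\bar\phi_x\cdot\psi_y=1-\tfrac12\sum_z\cA(x,z)|\psi_z-\psi_y|^2=1+O(\Theta/g).
\]
Expanding the chart gives, on $B(y^1)$,
\[
\Xi=\xi+u\psi_y+O(\Theta/g),\qquad\xi\cdot\psi_y=O(\Theta/g).
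\]
With \eqref{upper}, it follows that
\[
n_y=n_y(\xi)+n_y(u)+O(\Theta g^{-1/2}),\qquad q_x(\xi)\le q_x(\Xi)+\Theta g^{-1/2}.
\]
Also $|\hat\phi_y-(Q\phi)_y|\le\Theta/g$, so that $F_y^*=F_y(\phi,\psi)+n_y(u)+O(\Theta g^{-1/2})$. The statements on $I_y$ now follow from the identity
\[
F_y(\phi,\psi)=p_y+n_y(\xi)+\gamma_y(\xi)+2\sum_{x\in B_y}\xi_x\cdot(E_1\psi)_x .
\]
Finally, $q_x(\phi)\le(1+\lambda/4)q_x(\xi)+(1+4/\lambda)q_x(\bar\phi)$, and $q_x(\bar\phi)\le\rho^C\tau/L$ by \eqref{upper} and Lemma~\ref{lem:lin}(iii).
\end{proof}

\subsection{Step 4} Define
\[
f_y=\exp\Big(-I_y\one_{y\text{ quiet}}-\sum_{x\in B_y}\omega_x\cdot(E_2\omega)_x\Big)-1,\qquad T(V)=e^{-I(V^\rho)}.
\]
The exponential inside the expectation in \eqref{exact} equals $T(\cW)\prod_y(1+f_y)$. By Lemma~\ref{lem:quiet},
\begin{equation}\label{f}
|f_y|\le\Theta\eta^{3/2}\exp\Big(g^{-10}\sum_{x\in B(y^\rho)}|\omega_x|^2\Big).
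\end{equation}

Let $X_j$ be a connected component of a set $X\subset\T$, and let $[X_j]$ be the set of blocks it meets. A \emph{skeleton} of $X_j$ is a set $\bar X_j\subset[X_j]$ such that
\[
[X_j]\subset\bar X_j^{\,1},\qquad|\bar X_j|\le\max\{1,|X_j|/2\}.
\]
Skeletons exist. Indeed, for $|X_j|\ge2$, two-color a spanning tree of $X_j$ and take the blocks met by the smaller color class. A skeleton is connected by steps of length at most $3$. In what follows we average uniformly over the skeletons of each component, and write $\bar X=\bigcup_j\bar X_j$. Note that $X^\ell\subset B(\bar X^2)$.

Expand $\prod_y(1+f_y)$ as a sum over sets $Z$, and insert $1=\sum_V\one_{\cW=V}$. With $Y_0=V\cup\bar X$, write
\[
\one_{\cW=V}=\one_{\cW\cap Y_0^{3D}=V}\sum_{V'\cap Y_0^{3D}=\emptyset}(-1)^{|V'|}\one_{V'\subset\cW}.
\]
The integrand in \eqref{exact} becomes a sum of terms
\begin{equation}\label{term}
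(-1)^{|V'|}\,\one_{V'\subset\cW}\,\one_{\cW\cap Y_0^{3D}=V}\;T(V)\,K(X,\phi)\prod_{y\in Z}f_y .
\end{equation}
The \emph{support} of such a term is $Y=V\cup V'\cup\bar X\cup Z$. Let $K'(Y,\psi)$ be the expectation of the sum of all terms with support $Y$. Then
\[
W'=\mathrm{const}\cdot e^{-\sum_yq'_y}\sum_YK'(Y,\psi).
\]
A term depends only on $\psi$ and $\omega$ within block distance $3D+3\rho\le\ell$ of its support. If $\dist(Y_1,Y_2)>2\ell'$, the terms with support $Y_1\cup Y_2$ are exactly the products of a term with support $Y_1$ and one with support $Y_2$, and the two factors are independent. The construction commutes with block translations, and with $O(3)$ acting on $\psi$ and $\omega$ together. Hence $K'$ is an activity of range $\ell'$.

\subsection{Step 5} Put
\[
a_y=\big((1-\lambda')q'_y-\tau'\big)_+,\qquad b_y=\big((1-\mu)n_y-\tau/2\big)_+ .
\]
By \eqref{qnew} and the definition of a wild site,
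\begin{equation}\label{wild}
\one_{y\in\cW}\le e^{-\tau}e^{a_y+b_y}.
\end{equation}
The following is the main large-field estimate.

\begin{lemma}\label{lem:large}
On the event $\cW\cap Y_0^{3D}=V$,
\[
T(V)\,\hat G(X,\phi)\le e^{-\tau|V|}\exp\big(a(Y_0^{3D})+b(Y_0^{3D})\big).
\]
\end{lemma}

\begin{proof}
Let $s_y$ be the contribution of $B_y$ to $\ln\hat G(X,\phi)$. It vanishes unless $y\in\bar X^2$, and always $s_y\le(1-\lambda/2)F_y^*$. A site $y\in\bar X^2\setminus V^\rho$ is quiet, so Lemma~\ref{lem:quiet} gives
\begin{equation}\label{sy}
s_y\le\big((1-\lambda/4)n_y-\tau/2\big)_+\le b_y\qquad\text{for }y\notin V^\rho .
\end{equation}
It thus suffices to consider the sites of $\cU=V^{3D}$. We may assume that $F_y^*$ is finite on $\cU$, since otherwise $T(V)=0$.

Introduce the cutoff
\[
\chi(x)=\min\Big\{1,\Big(2-\frac{\dist(x,B(V))}{LD}\Big)_+\Big\},\qquad\chi_y=\chi(Ly).
\]
Then $\chi_y=1$ on $V^D$ and $\chi_y=0$ outside $V^{2D}$. The sites of $V^{2D}\setminus V^\rho$ are quiet, so $\ln T(V)\le-\sum_y\chi_yI_y+|V|$. Take the convex combination of the two bounds on $s_y$, with weights $\chi_y$ and $1-\chi_y$. This yields
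\begin{equation}\label{main}
\ln T(V)+s(\cU)\le p(\cU)+n(\cU)-\Omega+\sum_y\chi_y(\gamma_y(\xi)+\delta_y)+2|V|,
\end{equation}
where
\[
\Omega=\sum_{y\in\cU}\Big[\frac\lambda2\chi_yF_y^*+(1-\chi_y)\Big(p_y+\frac\lambda4n_y\Big)\Big].
\]

We next show that $\Omega$ controls all the energies. By the Poincar\'e inequality,
\[
|\hat\phi_y-(Q\phi)_y|^2\le1-|(Q\phi)_y|^2\le C\Lambda\,q(B_y;\phi)/g' .
\]
Hence $F_y(\phi,\psi)\le C\Lambda F_y^*$. We also have $n_y(\xi)\le2F_y(\phi,\psi)+2p_y$ and, on $B_y$,
\[
|\Xi_x|\le|\phi_x-\psi_y|+|\bar\phi_x-\psi_y|+|u_x| .
\]
Lemma~\ref{lem:lin}(ii), \eqref{poin} and \eqref{upper} therefore give
\begin{equation}\label{comp}
p_y+n_y(\xi)\le\rho^CF^*(y^\rho),\qquad n_y\le\rho^CL^2F^*(y^\rho).
\end{equation}
Where $\chi_y\ge\frac12$ we use \eqref{comp}, noting that $\chi_z\ge\frac14$ on $y^\rho$. Where $\chi_y<\frac12$ we use the second term in $\Omega$. The collar $\mathcal C=V^{2D+9}\setminus V^{D-9}$ consists of quiet sites, so that $n_y(\xi)\le n_y+\Theta g^{-1/2}$ there. We conclude that
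\begin{equation}\label{Om}
p(\cU)\le\rho^C\lambda^{-1}\Omega,\qquad n(\mathcal C;\xi)\le\rho^C\lambda^{-1}\Omega+|V|,\qquad n(\cU)\le L^3\Omega .
\end{equation}

Apply \eqref{zero} to $v=\chi\xi$. It gives $\sum_y\chi_y\gamma_y(\xi)=\sum_y\gamma_y((\chi_y-\chi)\xi)$, and only sites with $y^2\subset\mathcal C$ contribute. The Cauchy--Schwarz inequality, \eqref{poin} and Lemma~\ref{lem:lin}(ii) give $|\gamma_y(v)|^2\le\rho^Cp(y^{2r})\,n_y(v)$. By Lemma~\ref{lem:lin}(iv) with $\kappa=C/D$, and \eqref{Om},
\[
\Big|\sum_y\chi_y(\gamma_y(\xi)+\delta_y)\Big|\le\rho^C(D^{-1}+\eta)\big(p(\cU)+n(\mathcal C;\xi)\big)\le\frac\Omega4+|V| .
\]
Here we used that $D$ is much larger than $\rho^C/\lambda$.

By \eqref{Om} and \eqref{scales}, $\Omega/2\ge2\lambda'p(\cU)+\mu\,n(\cU)$. Since every site of $V$ is wild,
\[
|V|\le\frac{p(\cU)}{L\tau}+\frac{n(\cU)}{\tau^2}\le\frac{\Omega}{L^{3/4}\tau}.
\]
Finally, $(1-2\lambda')p_y\le(1-\lambda')q'_y$ by \eqref{qnew}. The right side of \eqref{main} is therefore at most
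\[
a(\cU)+b(\cU)+(\tau'+\tau)|\cU|-\tfrac14L^{3/4}\tau|V|+3|V| .
\]
As $|\cU|\le\ell^3|V|$ and $\tau'\le L^{1/10}\tau$, the lemma follows.
\end{proof}

The factors $e^{b_y}$ are harmless, by the following Gaussian bound, which is proved in the appendix.

\begin{lemma}\label{lem:gauss}
For all $Y\subset\T'$,
\[
\E\exp\Big[\Big(1+\frac\mu4\Big)\Big(b(Y^{3D})+g^{-9}\sum_{x\in B(Y^\rho)}|\omega_x|^2\Big)\Big]\le2^{|Y|}.
\]
Moreover, $\mathbb P(n_y>\tau/2)\le e^{-\tau/5}$ for every $y$.
\end{lemma}

\subsection{Step 6} By \eqref{K2} and \eqref{K3}, each component of $X$ satisfies
\begin{equation}\label{old}
|K(X_j,\phi)|\le(\Theta\eta^{3/2})^{|\bar X_j|}L^{-3|X_j|}\hat G(X_j,\phi).
\end{equation}
If $|X_j|\ge2$, an additional factor $\eta^{1/4}$ can be included. To see this, write $\eta^n=\eta^{3n/4}\eta^{n/8}\eta^{n/8}$ with $n=|X_j|\ge2|\bar X_j|$.

We estimate \eqref{term} using \eqref{f}, \eqref{wild}, \eqref{old} and Lemma~\ref{lem:large}. The set $V'$ is disjoint from $Y_0^{3D}$, so each $a_y$ and each $b_y$ occurs at most once. The $a_y$ are bounded in total by $\ln G'(Y,\psi)$, where $G'$ is the regulator at the new scale. The $b_y$ are integrated by Lemma~\ref{lem:gauss}.

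Every site of $Y$ belongs to $V$, $V'$, $Z$ or a skeleton, and each such membership supplies a factor $\Theta\eta^{3/2}$ or smaller. There are at most $8^{|Y|}$ choices of $(V,V',Z)$, and $\sum_{X\subset B(Y^1)}L^{-3|X|}\le e^{27|Y|}$. Hence
\[
|K'(Y,\psi)|\le(\Theta\eta^{3/2})^{|Y|}G'(Y,\psi)\le\eta'^{|Y|}G'(Y,\psi),
\]
which is \eqref{K2} at the new scale.

It remains to prove \eqref{K1} for $Y=\{y\}$. A term gains an extra factor $\eta^{1/4}$ if $V\cup V'\ne\emptyset$, if $|X|\ge2$, or if both $X$ and $Z$ are non-empty. Therefore
\begin{equation}\label{lin}
K'(\{y\},\psi)=\E f_y+\sum_{x\in B_y}\E\big[K(\{x\},\phi)\one_{\cW\cap y^{3D}=\emptyset}\big]+O(\Theta\eta^{7/4}G').
\end{equation}
If $p_z>L\tau$ for some $z\in y^{3D}$, the sum vanishes and $G'\ge e^\tau$. Then \eqref{K1} follows from \eqref{f}. Assume from now on that $p_z\le L\tau$ on $y^{3D}$, and rotate so that $\psi_y=e_3$.

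By Lemma~\ref{lem:gauss}, the event $\cW\cap y^{3D}=\emptyset$ now fails with probability at most $g^{-1}$. Lemma~\ref{lem:quiet} and \eqref{f} give
\begin{equation}\label{Ef}
\E f_y=\delta_y+c+O(\eta^2).
\end{equation}
We claim that, for $x\in B_y$,
\begin{equation}\label{EK}
\E\big[K(\{x\},\phi)\one_{\cW\cap y^{3D}=\emptyset}\big]=\Phi_x(\partial_x\bar\phi^\perp)+O(\Theta g^{-1/2}).
\end{equation}

Consider first the part of the event on which $q_{x'}(\phi)>\tau$ for some $x'\in x^\ell$. By Lemma~\ref{lem:quiet}, $n_z>\tau/2$ for some $z\in y^1$ there. By \eqref{K3}, \eqref{sy}, Lemma~\ref{lem:gauss} and H\"older's inequality, this part contributes at most $Ce^{-\mu\tau/25}\le g^{-1}$.

On the remaining part, $K(\{x\},\phi)=k(\zeta)$. Here $\zeta$ is defined by $O\phi=\phi^\zeta$ on $x^{2\ell}$, where $O$ is the rotation about an axis orthogonal to $e_3$ that takes $\phi_x$ to $e_3$. Let $\varpi$ be the restriction of $\sqrt g\,\Xi$ to $x^{2\ell}$. This Gaussian vector has dimension at most $\ell^C$ and covariance between $\Theta^{-1}$ and $L^3$, so $|\varpi|\le\tau$ with probability at least $1-g^{-1}$. On that ball, $\zeta$ is a smooth function of $\varpi$. To first order $\phi^\perp=\bar\phi^\perp+\Xi^\perp$, and Taylor expansion of the charts gives
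\[
\zeta=\partial_x\bar\phi^\perp+\partial_x\Xi^\perp+\mathcal R(\varpi),\qquad|\mathcal R|+|\nabla\mathcal R|\le\Theta g^{-1/2}.
\]
Adding $\mathcal R$ amounts to shifting the variables $\varpi^\perp_{x'}$, $x'\ne x$. This shift is injective on the ball, and changes the Gaussian density there by a factor $1+O(\Theta g^{-1/2})$. So it changes the law by at most $\Theta g^{-1/2}$ in total variation. Since $|k|\le1$, this proves \eqref{EK}.

Now insert \eqref{Ef} and \eqref{EK} into \eqref{lin}. The third component of $\partial_x\bar\phi$ is $O(\Theta g^{-1/2})$. By \eqref{taylor} and \eqref{extract}, the constant and quadratic terms therefore cancel up to $O(\eta^2)$. Lemma~\ref{lem:lin}(iii) bounds what remains:
\[
\sum_{x\in B_y}|\partial_x\bar\phi|^4\le\max_{x\in B_y}|\partial_x\bar\phi|^2\sum_{x\in B_y}|\partial_x\bar\phi|^2\le\ell^CL^{-2}d_y^2 .
\]
As $d_y\le\rho^Cq'(y^{\ell'})$, we arrive at
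\[
|K'(\{y\},\psi)|\le\big(\ell^CL^{-2}+\Theta\eta^{1/4}\big)\,\eta^{3/2}\,(1+q'(y^{\ell'}))^2\,G'(\{y\},\psi).
\]
The first factor is smaller than $L^{-3/20}=(\eta'/\eta)^{3/2}$. This is \eqref{K1} at the new scale, and Proposition~\ref{prop:step} is proved.

\appendix
\section{Proofs of Auxiliary Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Let $\|v\|_y^2=g\sum_{x\in B_y}(|\nabla v(x)|^2+L^{-2}|v_x|^2)$. Then
\[
\|v\|_y^2\le C\Lambda\,n(y^1;v),\qquad n_y(v)\le C\Lambda\sum_{z\in y^1}\|v\|_z^2 .
\]
The first bound follows from \eqref{q} and \eqref{poin}. For the second, apply the upper bound in \eqref{q} to $v$ times a cutoff which equals one on $B_y^\rho$, vanishes beyond distance $L/2$ from $B_y$, and has gradient at most $C/L$. Under the hypothesis of (iv), $\|\chi v\|_z\le C\kappa\|v\|_z$ for $z\in y^1$. This proves (iv).

We next use the argument of Combes and Thomas \cite{CT}. Let $|\nabla f|\le\kappa/L$, with $\kappa=1/(C\Lambda)$. Applying (iv) to $e^{\pm(f-f(Ly))}-1$ and summing over $y$, we get
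\[
\langle e^fv,\cN e^{-f}v\rangle\ge\tfrac12\langle v,\cN v\rangle\ge\alpha\|v\|_2^2,\qquad\alpha=\frac g{C\Lambda L^2}.
\]
Consequently, for $s\ge0$,
\[
|(\cN+s)^{-1}(x,x')|\le(\alpha+s)^{-1}e^{-|x-x'|/(C\Lambda L)} .
\]
The same exponential decay holds for $\cN^{-1/2}=\pi^{-1}\int_0^\infty s^{-1/2}(\cN+s)^{-1}ds$, and for $\cA_0=g'\cN^{-1}Q^T$. The field $\cA_0w$ minimizes $\sum_yF_y(\cdot,w)$, so $\cA_01=1$.

Define $\Gamma$ by deleting from $(2\cN)^{-1/2}$ the entries at block distance greater than $r$. Define $\cA$ from $\cA_0$ in the same way, but add the deleted entries of row $x$ to the entry of the block containing $x$. The errors are at most $g^Ce^{-\rho/(C\Lambda)}$, which is smaller than any power of $g^{-1}$. This gives the stated properties of $\cA$, $\Gamma$, $E_1$ and $E_2$. Since $\cA-\cA_0$ annihilates constants, it also gives
\begin{equation}\label{trunc}
\|(\cA-\cA_0)w\|_2\le g^{-100}\|\nabla w\|_2 .
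\end{equation}

For neighboring blocks, $|(Qv)_y-(Qv)_z|^2$ is at most $C/L$ times the Dirichlet energy of $v$ on the edges inside $B_y\cup B_z$. With \eqref{q}, this proves the first part of (i). Testing with the multilinear interpolation of $w$ shows that $\sum_yF_y(\cA_0w,w)\le C\Lambda g'\|\nabla w\|_2^2$. With \eqref{trunc}, this proves the second part.

The bound on $d_y$ in (ii) follows from (i) by summing along paths. The other quantities in (ii) and (iii) are unchanged if $w$ is replaced by $\tilde w=(w-w_y)\one_{y^{2r}}$, which satisfies $g'\|\nabla\tilde w\|_2^2\le Cd_y(w)$. So (i) and \eqref{q} give the rest of (ii) and the bound on the sum in (iii).

For the pointwise bound, let $v=\cA_0\tilde w$, and let $A$ be the operator of the form $\sum_xq_x$. The Euler--Lagrange equation is $Av=g'Q^T(\tilde w-Qv)$, and $\|Q^T\|=L^{-3/2}$. Hence
\[
\|Av\|_2^2\le gL^{-2}\sum_zF_z(v,\tilde w)\le C\Lambda gL^{-2}d_y(w).
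\]
The operator $A$ is translation invariant. By \eqref{q}, its symbol is at least $g\epsilon(k)/(6\Lambda)$, where $\epsilon(k)=\sum_i2(1-\cos k_i)$. The Cauchy--Schwarz inequality in Fourier space gives
\[
|\nabla v(x)|^2\le\frac{C\Lambda^2}{g^2}\|Av\|_2^2\;\frac1{|\T|}\sum_{k\ne0}\frac1{\epsilon(k)} .
\]
The last factor is bounded in three dimensions. Together with \eqref{trunc}, this proves (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
For a matrix $0\le M\le1-\mu/2$,
\[
\E\,e^{\langle\omega,M\omega\rangle/2}=\det(1-M)^{-1/2}\le e^{\Tr M/\mu}.
\]
For $A\subset\T'$, the quadratic form $n(A)$ in $\omega$ has rank at most $CL^3|A|$, and is bounded by $(\frac12+g^{-100})|\omega|^2$. We sum over the possible sets $A=\{y\in Y^{3D}:b_y>0\}$. The expectation in the lemma is then at most
\[
\sum_{A\subset Y^{3D}}e^{-\tau|A|/2}\,e^{CL^7|A|+g^{-7}|Y|}\le e^{g^{-7}|Y|}(1+e^{-\tau/4})^{\ell^3|Y|}\le2^{|Y|}.
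\]
The determinant formula also gives $\E e^{n_y/2}\le e^{CL^3}$, and the second claim follows from Markov's inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} T. Balaban, \emph{A low temperature expansion for classical $N$-vector models. I. A renormalization group flow}, Commun. Math. Phys. \textbf{167} (1995), 103--154.
\bibitem{B2} T. Balaban, \emph{The large field renormalization operation for classical $N$-vector models}, Commun. Math. Phys. \textbf{198} (1998), 493--534.
\bibitem{BO} T. Balaban, M. O'Carroll, \emph{Low temperature properties for correlation functions in classical $N$-vector spin models}, Commun. Math. Phys. \textbf{199} (1999), 493--520.
\bibitem{BCS} M. Biskup, L. Chayes, S. Starr, \emph{Quantum spin systems at positive temperature}, Commun. Math. Phys. \textbf{269} (2007), 611--657.
\bibitem{BY} D. Brydges, H.-T. Yau, \emph{Grad $\varphi$ perturbations of massless Gaussian fields}, Commun. Math. Phys. \textbf{129} (1990), 351--392.
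\bibitem{CT} J.-M. Combes, L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Commun. Math. Phys. \textbf{34} (1973), 251--270.
\bibitem{CG} M. Correggi, A. Giuliani, \emph{The free energy of the quantum Heisenberg ferromagnet at large spin}, J. Stat. Phys. \textbf{149} (2012), 234--245.
\bibitem{CGS} M. Correggi, A. Giuliani, R. Seiringer, \emph{Validity of the spin-wave approximation for the free energy of the Heisenberg ferromagnet}, Commun. Math. Phys. \textbf{339} (2015), 279--307.
\bibitem{DFF} N. Datta, R. Fern\'andez, J. Fr\"ohlich, \emph{Effective Hamiltonians and phase diagrams for tight-binding models}, J. Stat. Phys. \textbf{96} (1999), 545--611.
\bibitem{DLS} F. J. Dyson, E. H. Lieb, B. Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. \textbf{18} (1978), 335--383.
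\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. \textbf{50} (1976), 79--95.
\bibitem{FS} J. Fr\"ohlich, T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Commun. Math. Phys. \textbf{88} (1983), 151--184.
\bibitem{GK} K. Gaw\c edzki, A. Kupiainen, \emph{A rigorous block spin approach to massless lattice theories}, Commun. Math. Phys. \textbf{77} (1980), 31--64.
\bibitem{Kl} A. Klippel, \emph{Free-energy asymptotics of the two-dimensional quantum Heisenberg ferromagnet}, arXiv:2608.25506.
\bibitem{KT} T. Koma, H. Tasaki, \emph{Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models}, Phys. Rev. Lett. \textbf{68} (1992), 3248--3251.
\bibitem{LLW} Y. Li, E. H. Lieb, C. Wu, \emph{Exact results on itinerant ferromagnetism in multi-orbital systems on square and cubic lattices}, Phys. Rev. Lett. \textbf{112} (2014), 217201.
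\bibitem{L73} E. H. Lieb, \emph{The classical limit of quantum spin systems}, Commun. Math. Phys. \textbf{31} (1973), 327--340.
\bibitem{L89} E. H. Lieb, \emph{Two theorems on the Hubbard model}, Phys. Rev. Lett. \textbf{62} (1989), 1201--1204.
\bibitem{L93} E. H. Lieb, \emph{The Hubbard model: some rigorous results and open problems}, arXiv:cond-mat/9311033.
\bibitem{Mi} A. Mielke, \emph{Ferromagnetic ground states for the Hubbard model on line graphs}, J. Phys. A \textbf{24} (1991), L73--L77.
\bibitem{Na} Y. Nagaoka, \emph{Ferromagnetism in a narrow, almost half-filled $s$ band}, Phys. Rev. \textbf{147} (1966), 392--405.
\bibitem{OA1} OpenAI, \emph{Spontaneous magnetization in the quantum Heisenberg ferromagnet}, preprint (September 2026), github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Bloch's law for finite-range Heisenberg ferromagnets in three dimensions}, preprint (October 2026), github.com/openai/math.
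\bibitem{T92} H. Tasaki, \emph{Ferromagnetism in the Hubbard models with degenerate single-electron ground states}, Phys. Rev. Lett. \textbf{69} (1992), 1608--1611.
\bibitem{T03} H. Tasaki, \emph{Ferromagnetism in the Hubbard model: a constructive approach}, Commun. Math. Phys. \textbf{242} (2003), 445--472.
\bibitem{Ta} H. Tasaki, \emph{Physics and Mathematics of Quantum Many-Body Systems}, Springer, 2020.
\end{thebibliography}

\end{document}
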